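\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{lemm}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[Thm]{Definition}
\newtheorem{rem}[Thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{H}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\Z}{\mathfrak{Z}}
\newcommand{\RR}{\mathfrak{R}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\Pf}{P_{\rm f}}
\newcommand{\Lf}{L_{\rm f}}
\newcommand{\Jf}{J_{\rm f}}
\newcommand{\vac}{\Omega_{\rm vac}}
\newcommand{\dom}{\mathrm{dom}}

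\title{\bf On return to equilibrium\\ in the translation invariant Nelson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a quantum particle in $\R^3$, with no external potential, coupled through
a smooth form factor to a massive scalar Bose field at positive temperature.
For every temperature and every nonzero coupling, we prove that each normal state
converges to the KMS state on all translation invariant observables. Consequently
the particle forgets its initial momentum, its position spreads without bound,
its mean velocity tends to zero, and its mass shell dissolves.
The proof has two parts: (i) an operator algebraic form of Hopf's argument for
mixing; and (ii) an accessibility theorem for the asymptotic fields, obtained by
crossing four beams of high frequency.

\medskip\noindent
{\bf Mathematics Subject Classification.} Primary: 82C10, 46L55; Secondary: 81T10.

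\noindent
{\bf Keywords.} Nelson model; Return to equilibrium; Quantum friction; KMS states;
Tomita--Takesaki theory; Asymptotic fields.
\end{abstract}

\section{Introduction}

The translation invariant Nelson model \cite{Nelson} is given by the Hamiltonian
\begin{align}
H_{\rm Nelson}=\frac12p^2+\int_{\R^3}dk\,\ve(k)a(k)^*a(k)
+\int_{\R^3}dk\,v(k)\big(e^{ik\cdot x}a(k)+e^{-ik\cdot x}a(k)^*\big).
\end{align}
Here $x$ and $p=-i\nabla_x$ are the position and momentum of the particle,
$a(k)$ and $a(k)^*$ are bosonic annihilation and creation operators, and
$\ve(k)=\sqrt{k^2+m^2}$. Our standing assumption is:
\begin{description}
\item[(V)] $m>0$, and $v$ is a real, even Schwartz function with $v(k)\neq0$ for all
large $|k|$.
\end{description}
An example is $v(k)=g\,\ve(k)^{-1/2}e^{-k^2/\kappa^2}$, with any coupling constant
$g\neq0$ and any cutoff $\kappa>0$.

At zero temperature, the Hamiltonian at a small fixed total momentum has a simple
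ground state eigenvalue \cite{Fr,Mo}. Wave packets made from these ground states
move at constant velocity forever. Simplicity of the eigenvalue comes from the
ergodicity of a semigroup. Miyao \cite{Mi1} proved this ergodicity without
ultraviolet cutoff, and in \cite{Mi2} he placed it within Tomita--Takesaki theory,
guided by an analogy with the KMS states of quantum statistical mechanics.
In this paper we put the field in a KMS state and ask whether the
\emph{real time} dynamics is ergodic. Physically, the question is whether a heat
bath slows a moving particle down and brings it to thermal equilibrium.

Fix an inverse temperature $0<\beta<\infty$ and let $\rho=(e^{\beta\ve}-1)^{-1}$.
Let $\F$ be the Fock space over $L^2(\R^3)\oplus L^2(\R^3)$, with vacuum $\vac$ and
number operator $N$. The Araki--Woods representation \cite{AW} is defined by
\begin{align}
\tilde f=\sqrt{1+\rho}\,f\oplus\sqrt\rho\,\bar f,\qquad
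\phi(f)=a(\tilde f)+a(\tilde f)^*,\qquad W(f)=e^{i\phi(f)} .
\end{align}
Let $\RR$ be the von Neumann algebra generated by the $W(f)$, and set
$\Lf=d\Gamma(\ve\oplus-\ve)$ and $\Pf=d\Gamma(k\oplus-k)$. The observables of the
coupled system form the algebra $\M=\mathscr B(L^2(\R^3))\otimes\RR$ on
$\h=L^2(\R^3)\otimes\F$. Writing $f_x(k)=e^{-ik\cdot x}f(k)$, we define
\begin{align}
H=\frac12p^2+\Lf+\phi(v_x),\qquad \tau_t(X)=e^{itH}Xe^{-itH}.
\end{align}
The total momentum $P=p+\Pf$ commutes with $H$. The unitary operator
$\mathscr U=\mathscr Fe^{ix\cdot\Pf}$, where $\mathscr F$ is the Fourier
transformation, gives
\begin{align}\label{Fiber}
\mathscr UH\mathscr U^{-1}=\int^\oplus_{\R^3}H(P)\,dP,\qquad
H(P)=\frac12(P-\Pf)^2+\Lf+\phi(v).
\end{align}

An unconfined particle has no Gibbs state on $\M$. We therefore consider the algebra
of translation invariant observables,
\begin{align}
\M_0=\{B\in\M\,|\,e^{ia\cdot P}Be^{-ia\cdot P}=B\ \ \forall a\in\R^3\}.
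\end{align}
It is generated by the momentum $p$ and the field $\phi(f_x)$ seen from the
particle, and it carries a faithful normal $(\tau,\beta)$-KMS state $\omega$
(Proposition \ref{Equil}). Our main result is the following.

\begin{Thm}\label{Main}
Assume {\bf (V)} and let $0<\beta<\infty$. For every unit vector $\Psi\in\h$, the
vector $\Psi_t=e^{-itH}\Psi$ satisfies the following as $t\to\pm\infty$:
\begin{itemize}
\item[\rm(i)] $\la\Psi_t|B\Psi_t\ra\to\omega(B)$ for every $B\in\M_0$.
\item[\rm(ii)] $\|1_{\{|x|\ge\delta|t|\}}\Psi_t\|\to0$ for every $\delta>0$.
\item[\rm(iii)] $\sup_{y\in\R^3}\|1_{\{|x-y|\le R\}}\Psi_t\|\to0$ for every $R>0$.
\end{itemize}
In addition:
\begin{itemize}
\item[\rm(iv)] For almost every $P$, the operator $H(P)$ has no eigenvalue.
\end{itemize}
\end{Thm}

By (i), the distribution of $p$ converges to its equilibrium distribution, whatever
the initial momentum was. By (ii) and (iii), the motion is neither ballistic nor
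localized. By (iv), no sharp mass shell survives at positive temperature.

Earlier work falls into two groups. For confined systems with finitely many levels,
return to equilibrium was proved at small coupling, under a Fermi golden rule
condition, by spectral analysis of the Liouvillean \cite{JP,BFS,DJ}. Confined
classical systems were treated at arbitrary coupling in \cite{JP2}. For a mobile
particle, the same bosons may return to it arbitrarily often, and less is known.
Erd\H os \cite{Er} derived a linear Boltzmann equation in the weak coupling limit.
The closest results to ours are those of De Roeck and Fr\"ohlich \cite{DF} and of
De Roeck and Kupiainen \cite{DK}. They prove thermalization and diffusion for a
heavy, weakly coupled particle on a lattice with an internal degree of freedom.
We know of no earlier proof of (i) or (ii) for the Nelson model at any fixed
nonzero coupling. Theorem \ref{Main} needs no small parameter and no golden rule
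condition. On the other hand, it gives no rate of convergence, so it does not
establish diffusion. We also do not treat $m=0$ or remove the ultraviolet cutoff.

Our method comes from hyperbolic dynamics. Adding an outgoing wave does not change
the distant future of the particle, and adding an incoming wave does not change its
distant past. The asymptotic Weyl operators therefore play the role of stable and
unstable foliations. Hopf's argument, in the form given by Babillot \cite{Ba} and
Coud\`ene \cite{Co}, reduces mixing to the statement that only trivial observables
are invariant under both. This statement, which we call accessibility, is the main
point. We prove it by showing that four crossing beams of high frequency act on the
particle as an external potential localized in space and time. Four-wave
interactions are used for a related purpose in inverse problems \cite{KLU}.

Section \ref{SecAbs} states the abstract mixing criterion, and Section \ref{SecPf}
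proves it. Section \ref{SecNel} verifies its hypotheses for the Nelson model.
Accessibility is proved in Section \ref{SecAcc}, and Theorem \ref{Main} in Section
\ref{SecMain}. Appendices \ref{AppA} and \ref{AppB} construct the dynamics and the
equilibrium state.

\section{An abstract theory}\label{SecAbs}

In this section and the next, $\h$ is any separable Hilbert space, $H$ is any
self-adjoint operator on it, and $\tau_t(X)=e^{itH}Xe^{-itH}$. The commutant of a
set $\G$ is denoted by $\G'$.

\begin{define}
Let $\X$ be a weakly closed linear subspace of $\mathscr B(\h)$, let $\G_+$ and
$\G_-$ be subsets of $\mathscr B(\h)$, and let $\Omega\in\h$. We call
$(\X,\G_+,\G_-,\Omega)$ a \emph{Hopf system} if $\X$, $\G_+$ and $\G_-$ are
invariant under every $\tau_t$ and the following conditions hold:
\begin{description}
\item[(A. 1)] For $X\in\X$ and $t\in\R$ we have $\|\tau_t(X)\Omega\|=\|X\Omega\|$,
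and $X\Omega=0$ implies $X=0$.
\item[(A. 2)] Each $X\in\X$ is the strong limit of a bounded sequence $X_j\in\X$
such that, for both signs,
\[
\lim_{t\to\pm\infty}\big\|[\tau_t(X_j),G]\big\|=0\qquad\text{for all }G\in\G_\pm .
\]
\end{description}
\end{define}

\begin{Thm}\label{Hopf}
Let $(\X,\G_+,\G_-,\Omega)$ be a Hopf system and let $\Z=\X\cap\G_+'\cap\G_-'$.
If $X\in\X$ and $X\Omega\perp\Z\Omega$, then $\tau_t(X)\to0$ weakly as
$t\to\pm\infty$.
\end{Thm}

\section{Proof of the theorem in Section \ref{SecAbs}}\label{SecPf}

We use freely that bounded sequences in $\mathscr B(\h)$ have weakly convergent
subsequences.

\begin{lemm}\label{Limit}
Let $X\in\X$ and $t_n\to\pm\infty$. If $\tau_{t_n}(X)\to A$ weakly, then
$A\in\X\cap\G_\pm'$.
\end{lemm}

\begin{proof}
Clearly $A\in\X$. Take $X_j$ as in {\bf (A. 2)}. After passing to a diagonal
subsequence, $\tau_{t_n}(X_j)$ converges weakly to some $A_j$ for every $j$, and
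$A_j\in\X\cap\G_\pm'$. By {\bf (A. 1)},
\[
\|(A_j-A)\Omega\|\le\|(X_j-X)\Omega\|\to0 .
\]
A weak limit point $A_\infty$ of the bounded sequence $A_j$ thus lies in
$\X\cap\G_\pm'$ and satisfies $A_\infty\Omega=A\Omega$. By {\bf (A. 1)} again,
$A=A_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Hopf}]
We follow the idea of \cite{Co}. Suppose that $t_n\to+\infty$ and
$\tau_{t_n}(X)\to A$ weakly; the other sign is treated in the same way. It suffices
to show that $A=0$. Along a subsequence, $\tau_{-t_n}(A)$ converges weakly to some
$A_1$. Lemma \ref{Limit} gives $A\in\X\cap\G_+'$. This space is weakly closed and
$\tau$-invariant, so it contains $A_1$. Lemma \ref{Limit}, applied to $A$, gives
$A_1\in\G_-'$. Hence $A_1\in\Z$. Polarizing {\bf (A. 1)}, we obtain
\[
\|A\Omega\|^2=\lim_n\la A\Omega|\tau_{t_n}(X)\Omega\ra
=\lim_n\la\tau_{-t_n}(A)\Omega|X\Omega\ra=\la A_1\Omega|X\Omega\ra=0 .
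\]
Thus $A=0$.
\end{proof}

\section{The Nelson model at positive temperature}\label{SecNel}

\subsection{The dynamics and the equilibrium state}

We recall some facts about the Araki--Woods representation \cite{AW,DJ}. The algebra
$\RR$ is a factor, and it is generated by the $W(f)$ with $f\in C_c^\infty(\R^3)$.
The vector $\vac$ is cyclic and separating for $\RR$. Its modular operator is
$e^{-\beta\Lf}$, and its modular conjugation $\Jf$ is the second quantization of
$f\oplus g\mapsto\bar g\oplus\bar f$. We write $W'(f)=\Jf W(f)\Jf$. The commutation
relations read $[\phi(f),\phi(g)]=2i\,{\rm Im}\la f|g\ra$.

Set $\Lambda_{\rm f}=d\Gamma(\ve\oplus\ve)$ and $\Lambda=1+p^2+\Lambda_{\rm f}$, and
define the Fr\'echet space
\[
\D=\{\Psi\in\h\,|\,\|\Lambda^le^{lN}\Psi\|<\infty\ \ \forall l\in\mathbb N\}.
\]
Let $\PP$ be the unital algebra generated by the components of $p$ and the fields
$\phi(f_x)$, with $f$ a Schwartz function. The following proposition is proved in
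Appendix \ref{AppA}.

\begin{Prop}\label{Dyn}
\begin{itemize}
\item[\rm(i)] $H$ is essentially self-adjoint on $\D$. For $\Psi\in\D$, the map
$t\mapsto e^{-itH}\Psi$ is smooth with values in $\D$. Moreover $\tau_t(\M)=\M$.
\item[\rm(ii)] The following act continuously on $\D$: the elements of $\PP$; the
operators $e^{ia\cdot P}$, $W(f)$ and $W'(f)$ with $f\in C_c^\infty$; and smooth
functions of $x$ that are bounded together with all their derivatives.
\end{itemize}
\end{Prop}

The commutators $[H,p]$ and $[H,\phi(f_x)]$ belong to $\PP$. Hence
\begin{align}\label{Deriv}
[H,\PP]\subseteq\PP\qquad\text{on }\D .
\end{align}
The next proposition is proved in Appendix \ref{AppB}.

\begin{Prop}\label{Equil}
\begin{itemize}
\item[\rm(i)] The operators $W(f_x)e^{ia\cdot p}$, with $f\in C_c^\infty$ and
$a\in\R^3$, span a strongly dense $*$-subalgebra of $\M_0$. The operators
$e^{ia\cdot P}W'(f)$ span a strongly dense $*$-subalgebra of $\M_0'$.
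\item[\rm(ii)] There is a unit vector $\Omega\in\D\cap\dom(x)$, cyclic and separating
for $\M_0$, such that $\omega=\la\Omega|\,\cdot\,\Omega\ra$ is a $(\tau,\beta)$-KMS
state on $\M_0$. In particular, $\omega$ is $\tau$-invariant. Moreover,
$\la\Omega|p\,\Omega\ra=0$.
\end{itemize}
\end{Prop}

Stationarity gives bounds that are uniform in time. Let
\[
\mathscr S=\{e^{ia\cdot P}W'(f)\Omega\,|\,a\in\R^3,\ f\in C_c^\infty\}
\subset\D\cap\dom(x).
\]

\begin{lemm}\label{Stat}
The span of $\mathscr S$ is dense in $\h$. For $\Psi\in\mathscr S$, $B\in\PP$ and
$t\in\R$,
\begin{align}\label{StatBd}
\|Be^{-itH}\Psi\|=\|B\Omega\| .
\end{align}
\end{lemm}

\begin{proof}
The span is dense because $\Omega$ is cyclic for $\M_0'$. The unitaries
$e^{ia\cdot P}W'(f)$ leave $\D$ invariant and commute there with $B$. So the closure
$\bar B$ of $B|_\D$ is affiliated with $\M_0$. For $\Phi\in\D$, the number
\[
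\|B\Phi\|^2=\sup_n\la\Phi|\min\{|\bar B|^2,n\}\Phi\ra
\]
therefore depends only on the state that $\Phi$ defines on $\M_0$. For
$\Phi=e^{-itH}\Psi$, this state is $\omega$.
\end{proof}

\subsection{Construction of a Hopf system}

We use the dispersive estimate for the Klein--Gordon equation in three dimensions
(see, e.g., \cite[Section 2.5]{NS}):
\begin{align}\label{KG}
\|e^{it\ve(-i\nabla)}F\|_\infty\le C(1+|t|)^{-3/2}
\sum_{|\alpha|\le4}\|\partial^\alpha F\|_{L^1}.
\end{align}
For $f\in C_c^\infty$, set $f^t=e^{-it\ve}f$ and $W_t(f)=\tau_t(W(f^t))$, and let
\begin{align}
u_f(t,x)=2\,{\rm Im}\la f^t|v_x\ra
=-2\,{\rm Im}\int dk\,v(k)f(k)e^{ik\cdot x-it\ve(k)} .
\end{align}
For a function $u(t,x)$, we write $u[t]=\tau_t(u(t,x))$. The asymptotic fields are
obtained by Cook's method, as in \cite{HK}.

\begin{lemm}\label{Weyl}
The limits $W^\pm(f)=\lim_{t\to\pm\infty}W_t(f)$ exist in norm. They satisfy
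$W^\pm(f)^*=W^\pm(-f)$ and $\tau_s(W^\pm(f))=W^\pm(f^{-s})$. The following series
converge in norm:
\begin{align}
W(f)^*W^+(f)&=\sum_{n\ge0}i^n\int_{0<t_1<\dots<t_n}
u_f[t_1]\cdots u_f[t_n]\,d^nt,\label{Half}\\
W^+(f)^*W^-(f)&=\sum_{n\ge0}(-i)^n\int_{t_1>\dots>t_n}
u_f[t_1]\cdots u_f[t_n]\,d^nt.\label{Smat}
\end{align}
\end{lemm}

\begin{proof}
The operator $W(f^t)=e^{-it\Lf}W(f)e^{it\Lf}$ commutes with $p$, and
\[
W(f^t)^*\phi(v_x)W(f^t)=\phi(v_x)+u_f(t,x).
\]
Hence $\frac d{dt}W_t(f)=iW_t(f)u_f[t]$ on $\D$. By \eqref{KG}, $\|u_f[t]\|$ is
integrable in $t$. This proves the existence of the limits, and iteration gives the
two series. The remaining identities follow from $W_t(f)^*=W_t(-f)$ and
$\tau_s(W_t(f))=W_{t+s}(f^{-s})$.
\end{proof}

From now on, $\G_\pm=\{W^\pm(f)\,|\,f\in C_c^\infty\}$. For $q\in\R^3$, let
\[
\M_q=e^{iq\cdot x}\M_0
=\{X\in\M\,|\,e^{ia\cdot P}Xe^{-ia\cdot P}=e^{ia\cdot q}X\ \ \forall a\in\R^3\}.
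\]

\begin{Prop}\label{IsHopf}
For each $q\in\R^3$, $(\M_q,\G_+,\G_-,\Omega)$ is a Hopf system.
\end{Prop}

\begin{proof}
The three sets are $\tau$-invariant, and $\M_q$ is weakly closed. If $X\in\M_q$, then
$X^*X\in\M_0$ and $\|X\Omega\|^2=\omega(X^*X)$. Since $\omega$ is invariant and
faithful, {\bf (A. 1)} holds.

By Proposition \ref{Equil} (i) and Kaplansky's density theorem, it suffices to check
the limit in {\bf (A. 2)} for $X=e^{iq\cdot x}W(g_x)e^{ia\cdot p}$ with
$g\in C_c^\infty$. For such $X$,
\[
\|[\tau_t(X),W^\pm(f)]\|\le2\sup_x|\la g_x|f^t\ra|+2\|W^\pm(f)-W_t(f)\| .
\]
Both terms tend to zero as $t\to\pm\infty$, by \eqref{KG} and Lemma \ref{Weyl}.
\end{proof}

\section{Accessibility}\label{SecAcc}

This section proves the following theorem.

\begin{Thm}\label{Access}
Every $A\in\M\cap\G_+'\cap\G_-'$ is a multiplication operator by a scalar function
of $x$. Furthermore, $\M_q\cap\G_+'\cap\G_-'$ equals $\C1$ if $q=0$ and $\{0\}$ if
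$q\neq0$.
\end{Thm}

The difficulty is that the functions $u_f$ in \eqref{Smat} solve the Klein--Gordon
equation, so they form a thin family of external potentials. We recover a general
potential from the term of fourth order.

\subsection{Four beams}

Let
\[
k_1=(1,1,1),\quad k_2=(1,-1,-1),\quad k_3=(-1,1,-1),\quad k_4=(-1,-1,1),
\]
and let $\sigma_1=\sigma_2=1$, $\sigma_3=\sigma_4=-1$ and $w_j=\sigma_jk_j/\sqrt3$.
Fix nonzero $h_1,\dots,h_4\in C_c^\infty(\R^3)$. For large $\lambda>0$, define
\begin{align}
\theta_j&=\lambda k_j\cdot x-\sigma_j\ve(\lambda k_j)t,\qquad
\eta_j(q)=\ve(\lambda k_j+q)-\ve(\lambda k_j),\\
b_j(t,x)&=\int dq\,h_j(q)e^{iq\cdot x-i\sigma_jt\eta_j(q)},\qquad
u_j=e^{i\theta_j}b_j .
\end{align}
By {\bf (V)}, for large $\lambda$ each $u_j$ is a complex linear combination of two
functions $u_f$ with $f\in C_c^\infty$. For $S\subseteq\{1,2,3,4\}$, set
$k_S=\sum_{j\in S}k_j$ and $\theta_S=\sum_{j\in S}\theta_j$. We chose the vectors so
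that
\begin{align}\label{Reso}
\theta_1+\theta_2+\theta_3+\theta_4=0,\qquad
k_S\neq0\quad\text{if }1\le|S|\le3 .
\end{align}
Below, $\partial^\alpha$ denotes a derivative in $(t,x)$, and all constants are
independent of $\lambda$ and $t$.

\begin{lemm}\label{Beams}
For large $\lambda$, we have the following:
\begin{itemize}
\item[\rm(i)] $\|\partial^\alpha b_j(t,\cdot)\|_\infty\le
C_\alpha\min\{1,\lambda^4(1+|t|)^{-3/2}\}$.
\item[\rm(ii)] $\|\partial^\alpha b_1(t,\cdot)\,\partial^{\alpha'}b_2(t,\cdot)\|_\infty
\le C_{\alpha,\alpha'}(1+|t|)^{-2}$.
\item[\rm(iii)] For each $t$, $b_j(t,x)\to\check h_j(x-w_jt)$ uniformly in $x$ as
$\lambda\to\infty$, where $\check h_j(y)=\int dq\,h_j(q)e^{iq\cdot y}$.
\end{itemize}
\end{lemm}

\begin{proof}
As $\lambda\to\infty$, $\sigma_j\eta_j(q)\to w_j\cdot q$ locally uniformly, together
with all derivatives. This gives (iii). It also shows that $\partial^\alpha b_j$ has
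the same form as $b_j$, with $h_j$ replaced by a family that is bounded in
$C_c^\infty$. Now (i) follows from \eqref{KG}.

For (ii), let $\delta=|w_1-w_2|/2>0$ and $|t|\ge1$. Every $x$ satisfies
$|x-w_jt|\ge\delta|t|$ for $j=1$ or $j=2$. For this $j$ and large $\lambda$, the
$q$-gradient of the phase of $b_j$ has length at least $|x-w_jt|/2$ on the support of
$h_j$. The higher $q$-derivatives of the phase are $O(|t|)$. Two integrations by
parts give $|\partial^\alpha b_j(t,x)|\le Ct^{-2}$, and the other factor is bounded.
\end{proof}

\subsection{The effective potential}

Define
\begin{align}
T_\lambda=\sum_{\pi\in\mathfrak S_4}\int_{t_1>\dots>t_4}
u_{\pi(1)}[t_1]\cdots u_{\pi(4)}[t_4]\,d^4t,\qquad
Y(t,x)=\prod_{j=1}^4\check h_j(x-w_jt).
\end{align}

\begin{Prop}\label{Four}
There is a constant $c\neq0$ such that the bounded operator $T=c\int_\R Y[t]\,dt$
satisfies
\[
\lambda^6T_\lambda\Psi\to T\Psi,\qquad \lambda^6T_\lambda^*\Psi\to T^*\Psi
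\qquad(\lambda\to\infty)
\]
for all $\Psi\in\mathscr S$.
\end{Prop}

\begin{proof}
{\bf Step 1. Symbols.} For nonempty $S$, a \emph{symbol of type $S$ and order $r$}
is a finite sum of terms
\[
\gamma(\lambda)\prod_{j\in S}\partial^{\alpha_j}b_j(t,x)\;B,
\]
where $\gamma(\lambda)=O(\lambda^r)$ is a number, and the $\alpha_j$ and $B\in\PP$ do
not depend on $\lambda$. Let $\Psi\in\mathscr S$. By \eqref{StatBd} and Lemma
\ref{Beams} (i), such a symbol $D$ satisfies
\begin{align}\label{SymBd}
\|D(t)\Psi_t\|\le C\lambda^{r+4}(1+|t|)^{-3/2}.
\end{align}
If $S=\{1,2,3,4\}$, Lemma \ref{Beams} (ii) gives the better bound
\begin{align}\label{SymBd2}
\|D(t)\Psi_t\|\le C\lambda^{r}(1+|t|)^{-2}.
\end{align}

We have $e^{-i\theta_S}He^{i\theta_S}=H+\lambda k_S\cdot p+\lambda^2k_S^2/2$.
Therefore, by Proposition \ref{Dyn},
\begin{align}\label{Heis}
\frac d{dt}\tau_t(e^{i\theta_S}D)\Psi
=\tau_t\big(e^{i\theta_S}(\zeta_SD+\mathcal R_SD)\big)\Psi,
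\end{align}
where
\[
\zeta_S=\frac i2\lambda^2k_S^2,\qquad
\mathcal R_SD=i(\lambda k_S\cdot p+\partial_t\theta_S)D+\partial_tD+i[H,D].
\]
For a function $b$ of $x$, we have $p\,b=b\,p-i\nabla b$ and
$i[H,b]=\nabla b\cdot p-\frac i2\Delta b$. Also $\partial_t\theta_S=O(\lambda)$.
Together with \eqref{Deriv}, this shows that $\mathcal R_S$ preserves the type of a
symbol and raises its order by at most one.

\medskip
{\bf Step 2. An approximate solution.} Let $M=23$ and $D_\varnothing=1$. For
$1\le|S|\le3$ we have $\zeta_S\neq0$ by \eqref{Reso}, and we define recursively
\[
F_S=\sum_{j\in S}b_jD_{S\setminus\{j\}},\qquad
D_S=\zeta_S^{-1}\sum_{n=0}^{M}(-\zeta_S^{-1}\mathcal R_S)^nF_S .
\]
Each application of $\zeta_S^{-1}\mathcal R_S$ lowers the order by one. By induction
on $|S|$, $D_S$ is a symbol of type $S$, and
\begin{align}
D_S&=(-2i\lambda^{-2})^{|S|}c_S\prod_{j\in S}b_j
+(\text{a symbol of order }-2|S|-1),\label{Lead}\\
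(\zeta_S+\mathcal R_S)D_S&=F_S+R_S,\label{Rem}
\end{align}
where $R_S$ is a symbol of type $S$ and order $-M$. The constants are given by
$c_\varnothing=1$ and $c_S=|k_S|^{-2}\sum_{j\in S}c_{S\setminus\{j\}}$. They are all
strictly positive.

\medskip
{\bf Step 3. Comparison with the exact solution.} Define bounded operators by
\[
Z_\varnothing=1,\qquad
Z_S(t)=\sum_{j\in S}\int_{-\infty}^tu_j[s]\,Z_{S\setminus\{j\}}(s)\,ds .
\]
Then $T_\lambda=Z_{\{1,2,3,4\}}(+\infty)$. For $|S|\le3$, let
$E_S(t)=Z_S(t)\Psi-\tau_t(e^{i\theta_S}D_S)\Psi$. We have $E_\varnothing=0$, and
$E_S(t)\to0$ as $t\to-\infty$ by \eqref{SymBd}. By \eqref{Heis} and \eqref{Rem},
\[
\frac d{dt}E_S(t)=\sum_{j\in S}u_j[t]E_{S\setminus\{j\}}(t)
-\tau_t(e^{i\theta_S}R_S)\Psi .
\]
Lemma \ref{Beams} (i) gives $\int\|u_j[t]\|\,dt\le C\lambda^4$. Using \eqref{SymBd}
and induction, we find $\sup_t\|E_S(t)\|\le C\lambda^{4|S|-M}$.

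We insert this in the last integration. The phases cancel by \eqref{Reso}, so that
\[
T_\lambda\Psi=\int_\R\tau_t\Big(\sum_{j=1}^4b_jD_{\{j\}^c}\Big)\Psi\,dt
+O(\lambda^{16-M}).
\]
By \eqref{Lead}, the symbol in parentheses is $c\lambda^{-6}b_1b_2b_3b_4$ plus a
symbol of type $\{1,2,3,4\}$ and order $-7$, where
\[
c=(-2i)^3\sum_{j=1}^4c_{\{j\}^c}\neq0 .
\]
By \eqref{SymBd2}, the second part contributes $O(\lambda^{-7})$. Lemma \ref{Beams}
(ii), (iii) and dominated convergence now give $\lambda^6T_\lambda\Psi\to T\Psi$.

\medskip
{\bf Step 4. The adjoint.} The operator $T_\lambda^*$ is obtained from the recursion
of Step 3 with $u_j$ replaced by $\bar u_j$ and $\int_{-\infty}^t$ replaced by
$\int_t^{+\infty}$. Steps 1--3 apply with $(\theta_j,b_j)$ replaced by
$(-\theta_j,\bar b_j)$, and with a minus sign in the definition of $F_S$. This turns
$-2i$ into $2i$ in \eqref{Lead}, and hence $c$ into $\bar c$.
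\end{proof}

\subsection{Proof of Theorem \ref{Access}}

Let $A\in\M\cap\G_+'\cap\G_-'$. Replace $f$ by $sf$ in \eqref{Smat}, with $s\in\R$,
and compare powers of $s$. We see that $A$ commutes with the term of fourth order,
for every $f\in C_c^\infty$. Since $u_f$ is real linear in $f$, polarization and
complex linear extension show that $A$ commutes with $T_\lambda$ for large
$\lambda$. For $\Psi,\Psi'\in\mathscr S$ we thus have
\[
\la A^*\Psi'|T_\lambda\Psi\ra=\la T_\lambda^*\Psi'|A\Psi\ra .
\]
Proposition \ref{Four} and Lemma \ref{Stat} imply that $A$ commutes with
$\int Y[t]\,dt$.

Replacing each $h_j$ by $h_j(\cdot-q_j)$ multiplies $Y$ by
$\exp(i\sum_jq_j\cdot(x-w_jt))$. Since $w_1\ne w_2$, this factor can be made equal to
$e^{iq\cdot x-i\nu t}$ for any $q\in\R^3$ and $\nu\in\R$. So the strongly continuous
and integrable function
\[
t\mapsto\big[A,\tau_t\big(e^{iq\cdot x}Y(t,x)\big)\big]
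\]
has zero Fourier transform. In particular, it vanishes at $t=0$. The function
$Y(0,\cdot)$ is real analytic and nonzero, so it is nonzero almost everywhere. The
functions $e^{iq\cdot x}Y(0,x)$ therefore span a weak-$*$ dense subspace of
$L^\infty(\R^3)$. Hence $A$ commutes with every bounded function $\chi(x)$.

The same conclusion holds for $\tau_{-t}(A)$, so $A$ commutes with every
$\tau_t(\chi(x))$. Then $A$ commutes with the right hand side of \eqref{Half}, and
consequently with $W(f)$. Thus $A$ lies in the center of $L^\infty(\R^3)\otimes\RR$.
Because $\RR$ is a factor, $A$ is a scalar function of $x$.

If also $A\in\M_q$, this function is a multiple of $e^{iq\cdot x}$, which settles the
case $q=0$. Suppose that $q\neq0$ and $A\neq0$. Since $\M_q\cap\G_+'\cap\G_-'$ is
$\tau$-invariant, $\tau_t(e^{iq\cdot x})$ is a multiple of $e^{iq\cdot x}$ for every
$t$. But its derivative at $t=0$ on $\D$ is $ie^{iq\cdot x}(q\cdot p+q^2/2)$, which is
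not such a multiple. This is a contradiction. \qed

\section{Proof of Theorem \ref{Main}}\label{SecMain}

(i) Let $B\in\M_0$. By Proposition \ref{IsHopf} and Theorem \ref{Access}, we may apply
Theorem \ref{Hopf} to $X=B-\omega(B)1$. Hence $\tau_t(B)\to\omega(B)1$ weakly.

\medskip
(ii) The vectors with this property form a closed subspace. So it suffices to
consider $\Psi=C\Omega\in\mathscr S$, where $C=e^{ia\cdot P}W'(f)$. We have
\[
\tau_t(e^{iq\cdot x})\Psi=e^{iq\cdot x}\Psi
+i\int_0^t\tau_s\big(e^{iq\cdot x}(q\cdot p+q^2/2)\big)\Psi\,ds .
\]
Differentiating at $q=0$, we find that $\Psi_t\in\dom(x)$ and
\[
e^{itH}x\Psi_t=x\Psi+\int_0^t\tau_s(p)\Psi\,ds=x\Psi+C\int_0^tU_s\,p\,\Omega\,ds .
\]
Here $U_s$ is the unitary group defined by $U_sB\Omega=\tau_s(B)\Omega$ for
$B\in\M_0$. The second equality follows by approximating $p$ with bounded functions
of $p$. By (i), the only $U$-invariant vectors are the multiples of $\Omega$. Since
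$\la\Omega|p\,\Omega\ra=0$, the mean ergodic theorem gives $\|x\Psi_t\|=o(|t|)$.
Chebyshev's inequality yields (ii).

\medskip
(iii) For $q\neq0$, Theorems \ref{Hopf} and \ref{Access} show that
$\tau_t(e^{iq\cdot x})\to0$ weakly. Choose a Schwartz function
$\chi\ge1_{\{|x|\le R\}}$. By dominated convergence,
\[
\sup_y\la\Psi_t|\chi(x-y)\Psi_t\ra\le
C\int dq\,|\hat\chi(q)|\,|\la\Psi_t|e^{iq\cdot x}\Psi_t\ra|\to0 .
\]

\medskip
(iv) We work in the representation \eqref{Fiber}. Let $\Pi_E(P)$ be the
eigenprojections of $H(P)$, and let $\Pi(P)$ be their sum. The map $P\mapsto\Pi(P)$ is
measurable, because $\la\psi|\Pi(P)\psi\ra$ is the total mass of the atoms of a
measure that depends measurably on $P$. For $n\in\mathbb N$, consider
$B=W(f_x)e^{inp_1}W(f_x)^*\in\M_0$. Its fibers are
\[
B(P)=e^{inP_1}W(f)e^{-inP_{{\rm f},1}}W(f)^* .
\]
Apply (i) to the vectors $P\mapsto1_\Delta(P)\Pi(P)\psi$, with $\psi\in\F$ and
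$\Delta$ a bounded Borel set, and average over time. Since $\Delta$ is arbitrary, we
obtain
\begin{align}\label{Eig}
\sum_E\la\Pi_E(P)\psi|B(P)\Pi_E(P)\psi\ra=\omega(B)\|\Pi(P)\psi\|^2
\end{align}
for almost every $P$. The exceptional null set can be chosen independently of $n$,
and of $f$ and $\psi$ in countable dense sets.

Now let $n\to\infty$. The right hand side of \eqref{Eig} tends to zero, since $p_1$
has absolutely continuous spectrum. The operator $e^{-inP_{{\rm f},1}}$ converges
weakly to $|\vac\ra\la\vac|$. So the modulus of the left hand side tends to
$\sum_E|\la W(f)\vac|\Pi_E(P)\psi\ra|^2$. As $\vac$ is cyclic for $\RR$, we conclude
that $\Pi(P)=0$ for almost every $P$. \qed

\begin{rem}
\begin{itemize}
\item[1.] By (i), $\omega$ is the only normal $\tau$-invariant state on $\M_0$, and
the velocity autocorrelation $\la p\,\Omega|U_t\,p\,\Omega\ra$ tends to zero. In
particular, the Drude weight of the particle vanishes.
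\item[2.] Some assumption on the dispersion relation is necessary. Suppose that
$\ve\equiv1$, as for optical phonons. Then $e^{2\pi i\Lf}=1$, and the Trotter formula
shows that $e^{2\pi iH}$ is a conserved element of $\M_0$. As the coupling constant
tends to zero, it converges strongly to $e^{i\pi p^2}$. So it is not a scalar at
small coupling, and (i) fails.
\end{itemize}
\end{rem}

\appendix

\section{Proof of Proposition \ref{Dyn}}\label{AppA}

Let $a^\#$ be a creation or annihilation operator with test function $w$ or
$e^{-ix\cdot(k\oplus-k)}w$, where $\ve^lw$ is square integrable for every $l$. The
$j$-fold commutator of $\Lambda$ with $a^\#$ is a sum of operators of the same kind,
multiplied by polynomials of degree at most $j$ in $p$. Hence
\begin{align}\label{Num}
\|\Lambda^la^\#\Lambda^{-l}(N+1)^{-1/2}\|\le C_l .
\end{align}
The same bound holds with $1+\Lambda_{\rm f}$ in place of $\Lambda$.

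Let $K_0$ be a self-adjoint operator that commutes with $\Lambda$ and $N$ and is
bounded relative to $\Lambda^2$. Let $K_1$ be a symmetric finite sum of operators
$a^\#$. Denote by $I_n(t)$ the $n$-th term in the Dyson series for
$e^{-it(K_0+K_1)}$. If $\Psi$ has exactly $r$ bosons, then \eqref{Num} and
$(r+n)!\le2^{r+n}r!\,n!$ give
\[
\|\Lambda^le^{lN}I_n(t)\Psi\|
\le\frac{(C_l|t|)^n}{n!}e^{l(r+n)}\sqrt{\frac{(r+n)!}{r!}}\,\|\Lambda^l\Psi\|
\le\frac{(C_l'|t|)^n}{\sqrt{n!}}e^{(l+1)r}\|\Lambda^l\Psi\| .
\]
So the series converges in $\D$, and it solves the Schr\"odinger equation for the
symmetric operator $K_0+K_1$. It therefore defines a unitary group that acts smoothly
on $\D$. In particular, $K_0+K_1$ is essentially self-adjoint on $\D$.

The choice $K_0=p^2/2+\Lf$, $K_1=\phi(v_x)$ gives the first two assertions of (i).
The same argument applies to each fiber $H(P)$. The group $e^{itK_0}$ normalizes
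$\M$, and $e^{itK_1}\in\M$, so the Trotter formula gives $\tau_t(\M)=\M$. The choice
$K_0=0$ proves (ii) for the Weyl operators. The rest of (ii) follows from
\eqref{Num} and the Leibniz rule. \qed

\section{Proof of Proposition \ref{Equil}}\label{AppB}

We work in the representation \eqref{Fiber}, in which $\h=L^2(\R^3,dP;\F)$. There
$x=i\nabla_P$ and $p=P-\Pf$, and $W(f_x)$ acts on each fiber as $W(f)$.

\medskip
{\bf Step 1. The uncoupled system.} The operators $B=W(f_x)e^{ia\cdot p}$ span a
$*$-algebra. Let $\mathfrak N$ be its strong closure, and set
\[
\Omega_0(P)=e^{-\beta P^2/4}\vac,\qquad L_0=\tfrac12(p^2-P^2)+\Lf,\qquad
J=\Jf\,e^{\Pf\cdot\nabla_P}.
\]
The vectors $B\Omega_0=e^{ia\cdot P}e^{-\beta P^2/4}W(f)\vac$ span a dense subspace.
Since $\Jf\Pf\Jf=-\Pf$, the operator $J$ is an antiunitary involution. It fixes
$\Omega_0$ and satisfies
\[
JpJ=P,\qquad JW(f_x)J=W'(f),
\]
where $W'(f)$ denotes the operator of the original representation, transported by
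$\mathscr U$. Hence $J\mathfrak NJ$ is generated by the operators
$e^{ia\cdot P}W'(f)$, and it commutes with $\mathfrak N$. So $\Omega_0$ is cyclic and
separating for $\mathfrak N$.

The group $e^{itL_0}$ fixes $\Omega_0$ and normalizes $\mathfrak N$. Moreover,
\[
Je^{-\beta L_0/2}B\Omega_0
=J\big(e^{ia\cdot P}e^{-\beta p^2/4}\Jf W(f)^*\vac\big)
=e^{-ia\cdot p}e^{-\beta P^2/4}W(f)^*\vac=B^*\Omega_0 .
\]
By Kaplansky's theorem, the vectors $B\Omega_0$ span a core for the Tomita operator
of $\{\mathfrak N,\Omega_0\}$. That operator is therefore a closed restriction of
$Je^{-\beta L_0/2}$. Its domain is dense and invariant under $e^{itL_0}$, so it is a
core for $e^{-\beta L_0/2}$, and the two operators coincide. Thus the modular
operator is $e^{-\beta L_0}$ and the modular conjugation is $J$.

The Tomita--Takesaki theorem \cite[Theorem 2.5.14]{BR} now gives
$\mathfrak N'=J\mathfrak NJ$. Hence $\mathfrak N$ consists of the operators that
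commute with $\RR'$ and with all $e^{ia\cdot P}$. That is, $\mathfrak N=\M_0$. This
proves (i).

\medskip
{\bf Step 2. The coupled system.} We use the following theorem of Derezi\'nski,
Jak\v si\'c and Pillet \cite[Section 5]{DJP}. Let $\Omega_0$ be cyclic and separating
for a von Neumann algebra, with modular operator $e^{-\beta L_0}$ and modular
conjugation $J$. Let $Q$ be a self-adjoint operator affiliated with the algebra, with
$\Omega_0\in\dom(e^{-\beta Q/2})$. Suppose that $L_0+Q$ and $L_0+Q-JQJ$ are
essentially self-adjoint on the intersections of the domains of their summands. Then
$\Omega_0\in\dom(e^{-\beta(L_0+Q)/2})$. The vector $e^{-\beta(L_0+Q)/2}\Omega_0$ is
cyclic and separating, and after normalization it defines a $\beta$-KMS state for the
dynamics implemented by $e^{it(L_0+Q)}$.

We take $Q=\phi(v_x)$. It has a Gaussian distribution in the vector $\Omega_0$, and
$JQJ$ is the field operator $\Jf\phi(v)\Jf$ of the original representation. So the
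hypotheses hold by Appendix \ref{AppA}. Since $L_0+Q=H-P^2/2$ and $P$ commutes with
$\M_0$, the perturbed dynamics is $\tau$. Let $\Omega$ be the normalization of
$e^{-\beta(L_0+Q)/2}\Omega_0$.

\medskip
{\bf Step 3. Regularity of $\Omega$.} Let $H_0(P)=\frac12(P-\Pf)^2+\Lf$. For imaginary
$z$, the Dyson series shows that the fiber of $e^{-z(L_0+Q)}\Omega_0$ at $P$ is
\begin{align}\label{Series}
e^{(z-\beta/2)P^2/2}\sum_{n\ge0}(-z)^n\int
e^{-zs_0H_0(P)}\phi(v)e^{-zs_1H_0(P)}\cdots\phi(v)e^{-zs_nH_0(P)}\vac\,ds .
\end{align}
The integral is over the simplex $s_j\ge0$, $\sum_js_j=1$, which has volume $1/n!$.

We estimate this series for $0\le{\rm Re}\,z\le\beta/2$. Write $\Lf=L_+-L_-$ with
$L_+=d\Gamma(\ve\oplus0)$ and $L_-=d\Gamma(0\oplus\ve)$. Move all factors
$e^{zs_jL_-}$ to the right, where they act trivially on $\vac$. This multiplies the
second component of $\tilde v$, in each creation and annihilation operator, by a
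function of modulus at most $e^{\beta\ve/2}$. Since $e^{\beta\ve}\rho=1+\rho$ is
bounded, the new test functions are dominated by $C|v|$. The remaining exponentials
are contractions that commute with $\Lambda_{\rm f}$ and $N$. By \eqref{Num}, the
$n$-th term of the sum, multiplied by $(1+\Lambda_{\rm f})^le^{lN}$, has norm at most
$(C_l|z|)^n/\sqrt{n!}$, uniformly in $P$.

So \eqref{Series} defines an $\h$-valued function that is continuous for
$0\le{\rm Re}\,z<\beta/2$ and analytic in the interior. It equals
$e^{-z(L_0+Q)}\Omega_0$ there, by uniqueness of analytic continuation. Letting
$z\uparrow\beta/2$, we see that $\Omega(P)$ is a constant multiple of \eqref{Series}
at $z=\beta/2$.

In the $n$-th term, some $s_j$ is at least $1/(n+1)$. For this $j$,
\[
|P|^le^{-\beta s_j(P-\Pf)^2/8}\le C_l(n+1)^{l/2}(1+\Lambda_{\rm f})^l .
\]
A derivative in $P$ produces $n+1$ terms, and in each of them it replaces one factor
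$e^{-\beta s_i(P-\Pf)^2/4}$ by a function of $P-\Pf$ bounded by
$Ce^{-\beta s_i(P-\Pf)^2/8}$. It follows that
\[
\sup_P\,(1+|P|)^l\Big(\|(1+\Lambda_{\rm f})^le^{lN}\Omega(P)\|
+\|\nabla_P\Omega(P)\|\Big)<\infty\qquad\text{for all }l .
\]
Hence $\Omega\in\D\cap\dom(x)$. Finally, $v$ is even, so the reflection
$(P,k)\mapsto(-P,-k)$ fixes $\Omega$ and reverses $p$. Thus
$\la\Omega|p\,\Omega\ra=0$. \qed

\begin{thebibliography}{99}

\bibitem{AW} H. Araki, E. J. Woods, Representations of the canonical commutation
relations describing a nonrelativistic infinite free Bose gas, J. Math. Phys. 4
(1963), 637--662.

\bibitem{Ba} M. Babillot, On the mixing property for hyperbolic systems, Israel J.
Math. 129 (2002), 61--76.

\bibitem{BFS} V. Bach, J. Fr\"ohlich, I. M. Sigal, Return to equilibrium, J. Math.
Phys. 41 (2000), 3985--4060.

\bibitem{BR} O. Bratteli, D. W. Robinson, Operator Algebras and Quantum Statistical
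Mechanics 1, second edition, Springer, 1987.

\bibitem{Co} Y. Coud\`ene, On invariant distributions and mixing, Ergodic Theory
Dynam. Systems 27 (2007), 109--112.

\bibitem{DF} W. De Roeck, J. Fr\"ohlich, Diffusion of a massive quantum particle
coupled to a quasi-free thermal medium, Comm. Math. Phys. 303 (2011), 613--707.

\bibitem{DK} W. De Roeck, A. Kupiainen, Diffusion for a quantum particle coupled to
phonons in $d\ge3$, Comm. Math. Phys. 323 (2013), 889--973.

\bibitem{DJ} J. Derezi\'nski, V. Jak\v si\'c, Return to equilibrium for Pauli--Fierz
systems, Ann. Henri Poincar\'e 4 (2003), 739--793.

\bibitem{DJP} J. Derezi\'nski, V. Jak\v si\'c, C.-A. Pillet, Perturbation theory of
$W^*$-dynamics, Liouvilleans and KMS-states, Rev. Math. Phys. 15 (2003), 447--489.

\bibitem{Er} L. Erd\H os, Linear Boltzmann equation as the long time dynamics of an
electron weakly coupled to a phonon field, J. Stat. Phys. 107 (2002), 1043--1127.

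\bibitem{Fr} J. Fr\"ohlich, Existence of dressed one electron states in a class of
persistent models, Fortschr. Phys. 22 (1974), 159--198.

\bibitem{HK} R. H\o egh-Krohn, Asymptotic fields in some models of quantum field
theory. I, J. Math. Phys. 9 (1968), 2075--2080.

\bibitem{JP} V. Jak\v si\'c, C.-A. Pillet, On a model for quantum friction III.
Ergodic properties of the spin-boson system, Comm. Math. Phys. 178 (1996), 627--651.

\bibitem{JP2} V. Jak\v si\'c, C.-A. Pillet, Ergodic properties of classical
dissipative systems I, Acta Math. 181 (1998), 245--282.

\bibitem{KLU} Y. Kurylev, M. Lassas, G. Uhlmann, Inverse problems for Lorentzian
manifolds and non-linear hyperbolic equations, Invent. Math. 212 (2018), 781--857.

\bibitem{Mi1} T. Miyao, On the semigroup generated by the renormalized Nelson
Hamiltonian, J. Funct. Anal. 276 (2019), 1948--1977.

\bibitem{Mi2} T. Miyao, On renormalized Hamiltonian nets, Ann. Henri Poincar\'e 22
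(2021).

\bibitem{Mo} J. S. M\o ller, The translation invariant massive Nelson model: I. The
bottom of the spectrum, Ann. Henri Poincar\'e 6 (2005), 1091--1135.

\bibitem{NS} K. Nakanishi, W. Schlag, Invariant Manifolds and Dispersive Hamiltonian
Evolution Equations, European Mathematical Society, 2011.

\bibitem{Nelson} E. Nelson, Interaction of nonrelativistic particles with a quantized
scalar field, J. Math. Phys. 5 (1964), 1190--1197.

\end{thebibliography}
\end{document}
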